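# The artinian conjecture over an arbitrary additive category

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all the additive categories over which the artinian conjecture of Lannes and Schwartz holds. For an essentially small additive category $\mathcal A$ and a nonzero noetherian ring $k$, the category of all functors from $\mathcal A$ to $k$-modules is locally noetherian if and only if the morphisms out of each object of $\mathcal A$ are well-quasi-ordered by factorization. More precisely, for any additive functor $M$, all tensor powers of the linearization $k[M]$ are noetherian as soon as $M\times M$ is noetherian as a functor to sets. The theorem of Putman, Sam and Snowden is the case of projective modules over a finite ring. The proof uses no Gröbner bases. It rests on a generalization of grassmannian functor categories, a density lemma and the homology of abelian groups.

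**Résumé.** Nous caractérisons les catégories additives sur lesquelles vaut la conjecture artinienne : les foncteurs vers les modules sur un anneau noethérien non nul forment une catégorie localement noethérienne exactement lorsque les foncteurs ensemblistes représentables sont noethériens.

*Keywords:* functor categories, generic representations, noetherian objects, well-quasi-orders, grassmannians.

*MSC:* 18A25 (06A07, 16P40, 18E05, 20J05, 55S10).

## Introduction

Let $\mathcal A$ be an essentially small additive category and $k$ a left noetherian ring. We write $\mathcal F(\mathcal A;k)$ for the category of all functors, additive or not, from $\mathcal A$ to left $k$-modules. Put $h_a=\mathcal A(a,-)$, and let $k[X]$ be the free module on a set $X$. The projective functors $k[h_a]$ generate $\mathcal F(\mathcal A;k)$, which is therefore locally noetherian exactly when they are all noetherian.

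When $k$ is a finite field and $\mathcal A$ is the category of finite-dimensional $k$-vector spaces, this is Kuhn's category of generic representations [Ku]. Its study was long guided by the following statement, in which $P(V)=k[V]$.

**Conjecture 1** (artinian conjecture, Lannes–Schwartz). *Every tensor power $P^{\otimes n}$ is noetherian.*

Powell [Po1] treated $n=2$. Djament [Dj2] reached $n=3$ by combining his grassmannian functor categories [Dj1] with computations in modular representation theory. The conjecture was then proved by Putman–Sam [PS] and Sam–Snowden [SS] using Gröbner methods (see also [Dj3]). Their theorem covers the finitely generated projective modules over any finite ring, and its conclusion fails over every infinite ring [DTV, Prop. 11.1]. Djament and Touzé have obtained noetherianity theorems over infinite rings for polynomial functors [DT1] and for functors with finite-dimensional values [DT2].

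For a general additive source we know of no earlier criterion, and local noetherianity appears as a hypothesis in [DTV, §11]. It is not enough that the morphism sets be finite and the additive functors locally noetherian (Remark 3.7). We give a complete answer.

**Theorem 2.** *If $k\neq0$, the following are equivalent.*

1. *The category $\mathcal F(\mathcal A;k)$ is locally noetherian.*
2. *Every $h_a$ is noetherian as a functor to sets.*
3. *For every sequence of morphisms $f_i:a\to x_i$ with a common source, there are $i<j$ such that $f_j$ factors through $f_i$.*

This follows from a statement about a single functor, with no hypothesis on $\mathcal A$ or on the size of the values. For commutative $k$, the functor $k[M^n]$ below is the $n$-th tensor power of $k[M]$.

**Theorem 3.** *Let $M:\mathcal A\to\mathbf{Ab}$ be an additive functor. If $k\ne0$, the following are equivalent.*

1. *$k[M^n]$ is noetherian for every $n$.*
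2. *$k[M^2]$ is noetherian.*
3. *$M^2$ is noetherian as a functor to sets.*

Thus the case $n=2$ of the artinian conjecture always implies the others. The case $n=1$ does not (Proposition 3.8). Moreover, the answer does not depend on $k$: noetherianity over $\mathbb Q$ implies noetherianity over $\mathbb Z$ and in every characteristic. The analogous statement for equivariant polynomial rings is false [NSS, Ga].

**Corollary 4.** *The category $\mathcal F(\mathcal A;k)$ is locally noetherian when $\mathcal A$ is the category of:*

1. *finite abelian groups;*
2. *finitely generated free $\mathbb Z^n$-graded modules over $R[t_1,\dots,t_n]$, where $R$ is a finite ring and the grading is the monomial one;*
3. *finite products of Eilenberg–Mac Lane spaces $K(\mathbb F_2,n)$, $n\geq1$, with the homotopy classes of maps given by matrices of Steenrod operations.*

The first case is close to a theorem of Pol and Strickland [PoS] on abelian $p$-groups and surjections in characteristic zero. The third unites two finiteness theorems of the subject. On the spaces $K(V,1)$ it gives Conjecture 1 over $\mathbb F_2$, and on additive functors it gives the Massey–Peterson theorem that finitely generated unstable modules are noetherian [Sc, §1.8].

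The criterion of [SS] requires orders on morphism sets compatible with composition. The recent criterion of Ai and Shi [AS, Th. 1.7] requires that coloured objects be well-quasi-ordered. We assume no such structure, and return instead to the point of view of [Dj1, Dj2]. We study $\mathbb Z[M]\otimes T$, where $T$ is a tensor product of additive functors, and we grade its values by the annihilators of the elements of $M$. For vector spaces this is Djament's grading by the grassmannian. The proof has three parts.

1. The graded subfunctors satisfy the ascending chain condition.
2. A finitely generated subfunctor differs from a graded one by quotients of functors $k[h]/I_1\cdots I_r$, where the $I_s$ are relative augmentation ideals.
3. Group homology builds these last functors out of functors $\mathbb Z[Q]\otimes T'$ with $Q$ smaller than $M$, which allows a noetherian induction.

Over a finite field, the first part is the finiteness of polynomial grassmannian functors, proved in [Dj1]. In general there are infinitely many strata, the additive functors have infinite length, and this part is the longest. It uses a version of Jacobson's density argument, in the spirit of Zelmanowitz [Ze]. The products of difference operators in the second part are related to Powell's functors $\tilde\nabla_n$ [Po2].

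Section 1 studies the order-theoretic condition. Section 2 proves the first part above. Section 3 proves the other two, and then the main results. An appendix collects the standard facts that we use.

## 1. Narrow additive functors

Tensor products are taken over $\mathbb Z$ unless stated otherwise. An *additive functor* is an additive functor $\mathcal A\to\mathbf{Ab}$. Its *subobjects* are its additive subfunctors. Its *set-subfunctors* are the subfunctors, possibly empty, of the underlying functor to sets.

**The order condition.** Let $M$ be additive and $m\in M(x)$. We write $K_m\subset h_x$ for the kernel and $\langle m\rangle\subset M$ for the image of the morphism $h_x\to M$, $f\mapsto fm$. The subobject $\langle m\rangle$ is also the set-subfunctor generated by $m$.

**Lemma 1.1.** *The following are equivalent.*

1. *The set-subfunctors of $M$ satisfy the ascending chain condition.*
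2. *For every sequence of elements $m_i\in M(x_i)$ there are $i<j$ with $\langle m_i\rangle\supset\langle m_j\rangle$.*
3. *For every sequence of subobjects $L_i\subset M$ there are $i<j$ with $L_i\supset L_j$.*

*Proof.* A strictly increasing chain $(S_i)$ gives a sequence $m_i\in S_{i+1}\setminus S_i$ violating (2). Conversely, such a sequence gives the strictly increasing chain $\bigcup_{i\le j}\langle m_i\rangle$. Clearly (3) implies (2). Finally, $\langle m\rangle+\langle m'\rangle=\langle(m,m')\rangle$, so under (1) every subobject has the form $\langle m\rangle$, and (2) gives (3). ∎

We call such a functor **narrow**. Subobjects and quotients of narrow functors are narrow. By Ramsey's theorem, every sequence of subobjects of a narrow functor has a descending subsequence. Applied to graphs, this gives:

(G) *If $M\oplus N$ is narrow, every sequence of morphisms $\alpha_i:M_i\to N$, with $M_i\subset M$, has a subsequence in which each term is a restriction of the preceding ones.*

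**Lemma 1.2.** *Suppose that $M\oplus N$ is narrow.*

1. *The group $\operatorname{Hom}(M,N)$ is finite.*
2. *For every set-subfunctor $S\ne M$, there is a subobject $M'\not\subset S$ such that $\operatorname{Hom}(M',N)\to\operatorname{Hom}(L,N)$ is bijective for every subobject $L\subset M'$ with $L\not\subset S$.*

*Proof.* The first assertion follows from (G). If the second fails, there is a chain $M_0\supset M_1\supset\cdots$ for which no restriction map $\operatorname{Hom}(M_i,N)\to\operatorname{Hom}(M_{i+1},N)$ is bijective. These groups are finite, so infinitely many of the maps are not surjective. Choosing an element outside the image of each of them contradicts (G). ∎

**From the square to all powers.**

**Proposition 1.3.** *If $M^2$ is narrow, then $M^n$ is narrow for all $n$.*

*Proof.* It suffices to show that $A\oplus B\oplus C$ is narrow when the three sums of two factors are. Indeed, one then takes $A=C=M$ and $B=M^{n-2}$ and argues by induction.

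Let $(L_i)$ be a sequence of subobjects of $A\oplus B\oplus C$. After extraction, the sequences $L_i+C$ and $L_i\cap(B\oplus C)$ are descending. So are the projections $A_i$ of $L_i$ to $A$ and the intersections $C_i=L_i\cap C$. For $i<j$, the morphism $L_j\to(L_i+C)/L_i\simeq C/C_i$ vanishes on $L_j\cap(B\oplus C)$. It therefore induces
$$\varphi_{ij}:A_j\to C/C_i,$$
which is zero exactly when $L_j\subset L_i$. If $z\in L_j$ projects to $a$, then $\varphi_{ij}(a)$ is the class of any $c\in C$ with $z-c\in L_i$. Hence, for $i<j<l$ and $a\in A_l$,
$$\varphi_{il}(a)=\varphi_{ij}(a)+\varphi_{jl}(a)\quad\text{in }C/C_i .$$

Apply (G) to $A\oplus C/C_i$ for each $i$ in turn, and extract diagonally. We may then assume that $\varphi_{il}$ is the restriction of $\varphi_{ij}$ whenever $i<j<l$. The displayed relation shows that $\varphi_{jl}$ takes its values in $C_i/C_j$ for all $i<j$.

Let $\Gamma_j\subset A\oplus C$ be the inverse image of the graph of $\varphi_{j,j+1}$. There are $i<j$ with $\Gamma_i\supset\Gamma_j$. Given $a\in A_{j+1}$, choose $(a,c)\in\Gamma_j$. Then $c\in C_i$ and $(a,c)\in\Gamma_i$, so $\varphi_{i,j+1}(a)=\varphi_{i,i+1}(a)=0$. Thus $L_{j+1}\subset L_i$. ∎

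**Hypothesis 1.4.** Until the end of §3.2, $\mathcal M$ is a class of narrow additive functors closed under isomorphisms, subobjects, quotients and finite direct sums.

By Lemma 1.2, morphism sets in $\mathcal M$ are finite. In particular, each object of $\mathcal M$ is killed by a positive integer.

**Definition 1.5.** A *tensor functor of degree $d\ge0$* is a functor
$$T=E\otimes N_1\otimes\dots\otimes N_d\in\mathcal F(\mathcal A;k),$$
where $E$ is a finitely generated $k$-module and $N_i\in\mathcal M$. If $d>0$, we require that one prime $p$ kill $E$ and all the $N_i$. The tensor products are then over $\mathbb F_p$, and so are exact.

## 2. Study of tensor functors on categories of elements

### 2.1. A density lemma

An additive functor is *uniform* if it is nonzero and any two nonzero subobjects have nonzero intersection. Under a morphism between uniform functors, the inverse image of a nonzero subobject is nonzero.

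We call a family $(N_1,\dots,N_d)$ of uniform objects of $\mathcal M$ *rigid* if the restriction $\operatorname{Hom}(N_i,N_j)\to\operatorname{Hom}(L,N_j)$ is bijective for all $i,j$ and all nonzero $L\subset N_i$.

**Lemma 2.1.** *Any uniform objects $N_1,\dots,N_d$ of $\mathcal M$ contain nonzero subobjects forming a rigid family.*

*Proof.* Apply Lemma 1.2 with $S=0$ and target $\bigoplus N_j$. It gives nonzero $N_i'\subset N_i$ such that every morphism from a nonzero subobject of $N_i'$ to $N_j$ extends uniquely to $N'_i$. Put
$$N_i''=\bigcap_j\ \bigcap_{\alpha:N_i'\to N_j}\alpha^{-1}(N_j').$$
This is a finite intersection of nonzero subobjects of $N_i'$, so it is nonzero.

Let $\alpha:N_i'\to N_j$ and $\beta:N_j'\to N_l$. The composite $\beta\alpha$ is defined on $N_i''$ and extends to $N_i'$, so it maps $N_i''$ into $N_l'$. As $\beta$ is arbitrary, $\alpha(N_i'')\subset N_j''$. Hence a morphism from a nonzero subobject of $N_i''$ to $N_j''$ extends to $N_i''\to N_j''$. The extension is unique because the further extension to $N_i'\to N_j$ is. ∎

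For a rigid family, put $N=\bigoplus N_i$ and $\Lambda=\operatorname{End}(N)$, and let $e_i\in\Lambda$ be the projection onto $N_i$. We regard $N$ as a functor to left $\Lambda$-modules.

**Lemma 2.2.** *The finite ring $\Lambda$ is semisimple. Let $K$ be any additive functor and $V\subset\operatorname{Hom}(K,N)$ a finite $\Lambda$-submodule. Then there is a $\Lambda$-stable subobject $N'=\bigoplus N_i'$, with $0\ne N_i'\subset N_i$, such that for every object $y$, every $\Lambda$-linear map $V\to N'(y)$ has the form $v\mapsto v(f)$ for some $f\in K(y)$.*

*Proof.* A nonzero morphism $\alpha:N_i\to N_j$ is injective, by uniqueness of extensions from its kernel. Its inverse on $\alpha(N_i)$ extends to $N_j\to N_i$, and this extension is injective too. So $\alpha$ is an isomorphism. It follows that $\Lambda$ is a product of matrix rings over division rings, and that the modules $\Lambda e_i$ are simple.

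Next, every morphism $\beta$ to $N_j$ from a subobject $D$ of a finite direct sum of functors $N_i$ extends to the whole sum. This follows by induction on the number of summands. If $D\subset A\oplus B$, extend $\beta|_{D\cap A}$ to $\alpha:A\to N_j$. Then $\beta-\alpha\circ\mathrm{pr}_A$ factors through the image of $D$ in $B$, and we extend it to $B$.

Write $V=\bigoplus_s\Lambda v_s$ with $0\ne v_s:K\to N_{i(s)}$, and put
$$L_s=v_s\Big(\bigcap_{t\ne s}\ker v_t\Big)\subset N_{i(s)}.$$
If $L_s$ were zero, $v_s$ would factor through the image of $(v_t)_{t\ne s}$. By the extension property it would lie in $\sum_{t\ne s}\Lambda v_t$, which is false. So $L_s\neq0$. Set
$$N'=\bigcap_s\ \bigcap_{\lambda:N\to N_{i(s)}}\lambda^{-1}(L_s).$$
This subobject is $\Lambda$-stable, so it is the sum of the $N'_i=N'\cap N_i$. These are nonzero by uniformity.

If $u:V\to N'(y)$ is $\Lambda$-linear, then $u(v_s)=e_{i(s)}u(v_s)\in L_s(y)$. Choose $f_s\in K(y)$ with $v_s(f_s)=u(v_s)$ and $v_t(f_s)=0$ for $t\ne s$. Then $f=\sum f_s$ has the required property. ∎

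### 2.2. Noetherianity of tensor functors

The *category of elements* $\mathcal A_M$ has as objects the pairs $(x,m)$ with $m\in M(x)$. Its morphisms $(x,m)\to(y,m')$ are the $f:x\to y$ with $fm=m'$. A functor on $\mathcal A$ is viewed as a functor on $\mathcal A_M$ by forgetting $m$.

For set-subfunctors $S,S'$ of $M$, we write $S'\setminus S$ for the full subcategory of elements lying in $S'$ and not in $S$. We say that a functor is *noetherian on* a subcategory if its restriction is noetherian. We use fact (A1) of the appendix freely.

**Proposition 2.3.** *For $M\in\mathcal M$, every tensor functor $T$ is noetherian on $\mathcal A_M$.*

*Proof.* We use induction on the degree $d$, for all $M$ at once.

Let $d=0$, so that $T=E$ is constant. Given a strictly increasing chain of subfunctors $F_i$, choose $\varepsilon_i\in F_{i+1}(x_i,m_i)\setminus F_i(x_i,m_i)$. Since $M$ is narrow, there is an infinite set of indices within which morphisms $(x_i,m_i)\to(x_j,m_j)$ exist for all $i<j$. Within this set, $\varepsilon_i\in F_j(x_j,m_j)$ for $i<j$. So no $\varepsilon_j$ lies in the span of the earlier ones, although $E$ is noetherian. This is a contradiction.

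Now let $d>0$, and fix $p$ and $E$.

*Step 1: a minimal counterexample.* Call a datum $(M,S,N_1,\dots,N_d)$ *bad* if $T=E\otimes N_1\otimes\dots\otimes N_d$ is not noetherian on $M\setminus S$. Call it *critical* if it is bad, but ceases to be so whenever $S$ is strictly enlarged or one $N_i$ is replaced by a proper quotient. If the proposition fails, the ascending chain conditions provide a critical datum.

Take a critical datum and nonzero subobjects $N_i'\subset N_i$. Let $T'\subset T$ be the corresponding tensor functor. Then
$$T/T'\ \text{ is noetherian on }M\setminus S.\tag{1}$$
Indeed, $T/T'$ has a finite filtration whose $i$-th quotient embeds in the functor obtained from $T$ by replacing $N_i$ with $N_i/N_i'$.

Let also $M'\not\subset S$ be a subobject. Since $T$ is noetherian on $M\setminus(S\cup M')$, it follows from (1) that $T'$ is not noetherian on $M'\setminus S$. So the datum $(M',S\cap M',N_1',\dots,N_d')$ is bad. It is again critical. For $0\ne L\subset N'_i$, the quotient $N_i'/L$ embeds in $N_i/L$. For $S\cap M'\subsetneq S'\subset M'$, the category $M'\setminus S'$ lies in $M\setminus(S\cup S')$, and $S\cup S'\neq S$.

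In a critical datum each $N_i$ is uniform. It is nonzero, and if $L,L'\subset N_i$ were nonzero with $L\cap L'=0$, the embedding $N_i\to N_i/L\oplus N_i/L'$ would make $T$ noetherian on $M\setminus S$.

We may therefore shrink first the $N_i$, by Lemma 2.1, and then $M$, by Lemma 1.2. We obtain a critical datum in which $(N_i)$ is rigid and
$$\operatorname{Hom}(M,N)\to\operatorname{Hom}(\langle m\rangle,N)\ \text{ is bijective for all }(x,m)\text{ in }M\setminus S.\tag{2}$$
From now on, functors on $\mathcal A_M$ are restricted to $M\setminus S$.

*Step 2: removing the elements determined by $m$.* Define a functor to $\Lambda$-modules by
$$\bar N(x,m)=N(x)\big/\{\alpha(m):\alpha\in\operatorname{Hom}(M,N)\}.$$
An element $n\in N(x)$ defines a morphism $K_m\to N$, $f\mapsto fn$. This morphism is zero exactly when $n$ is the image of $m$ under a morphism $\langle m\rangle\to N$. By (2), we get a $\Lambda$-linear injection
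$$\bar N(x,m)\hookrightarrow\operatorname{Hom}(K_m,N).\tag{3}$$

For a $\Lambda$-module $U$, put $\Theta(U)=E\otimes e_1U\otimes\dots\otimes e_dU$, so that $T=\Theta\circ N$. The kernel of the epimorphism $T\to\Theta\circ\bar N$ is the sum of the images of finitely many morphisms
$$E\otimes\bigotimes_{j\ne i}N_j\to T,$$
namely those that insert $\alpha(m)$ in position $i$, for $\alpha\in\operatorname{Hom}(M,N_i)$. By induction on $d$, this kernel is noetherian. Hence $\Theta\circ\bar N$ is not.

The functor $\Theta$ is noetherian by (A2). It therefore has a quotient $\Theta_1$ such that $Y=\Theta_1\circ\bar N$ is not noetherian, while
$$(\Theta_1/\Theta_2)\circ\bar N\ \text{ is noetherian for every nonzero }\Theta_2\subset\Theta_1.\tag{4}$$
We shall show that $Y/F$ is noetherian for every nonzero subfunctor $F\subset Y$. This makes $Y$ noetherian, which is the desired contradiction.

*Step 3: a nonzero subfunctor is large.* Choose a nonzero element of some $F(x,m)$. It is the image of an element $t\in\Theta_1(V)$, for a finite submodule $V\subset\bar N(x,m)$. For $\Lambda$-linear maps $u_0,\dots,u_r:V\to U$, put
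$$\delta(u_0;u_1,\dots,u_r)=\sum_{J\subset\{1,\dots,r\}}(-1)^{r-|J|}\,\Theta_1\Big(u_0+\sum_{i\in J}u_i\Big)(t).$$
This expression vanishes identically for $r>d$, but not for $r=0$. Fix the largest $r$ for which it does not vanish identically. It is then independent of $u_0$, because
$$\delta(u_0+u;u_1,\dots,u_r)-\delta(u_0;u_1,\dots,u_r)=\delta(u_0;u_1,\dots,u_r,u)=0 .$$
Its values span a nonzero subfunctor $\Theta_2\subset\Theta_1$.

By (3), Lemma 2.2 applies to $V\subset\operatorname{Hom}(K_m,N)$ and gives a subobject $N'$. Let $\bar N'$ be its image in $\bar N$. Injections of $\Lambda$-modules split, so $Y'=\Theta_2\circ\bar N'$ is a subfunctor of $Y$. We claim that
$$Y'\subset F\quad\text{on }\langle m\rangle\setminus S.\tag{5}$$

Let $(y,m')$ be an object of $\langle m\rangle\setminus S$, say $m'=f_0m$. The module $Y'(y,m')$ is spanned by the elements $\delta(0;u_1,\dots,u_r)$ with $u_i:V\to\bar N'(y,m')$. Each $u_i$ lifts to $N'(y)$, so it is induced by some $f_i\in K_m(y)$. Every $f_0+\sum_{i\in J}f_i$ is then a morphism $(x,m)\to(y,m')$. On $V$ it induces $u_0+\sum_{i\in J}u_i$, where $u_0=\bar N(f_0)|_V$. Hence $F(y,m')$ contains $\delta(u_0;u_1,\dots,u_r)=\delta(0;u_1,\dots,u_r)$. This proves (5).

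*Step 4: conclusion.* The inclusion $\bar N'\subset\bar N$ splits at each object, so the construction $G\mapsto(G\circ\bar N)/(G\circ\bar N')$ is exact in $G$. Thus $(\Theta_2\circ\bar N)/Y'$ is a subquotient of $(\Theta\circ\bar N)/(\Theta\circ\bar N')$. The latter is a quotient of $T/T'$, where $T'=\Theta\circ N'$. By (1) and (4), $Y/Y'$ is noetherian.

By (5), $Y/F$ is therefore noetherian on $\langle m\rangle\setminus S$. It is also noetherian on $M\setminus(S\cup\langle m\rangle)$, because it is a quotient of $T$ and the datum is critical. So it is noetherian on $M\setminus S$. ∎

### 2.3. Graded subfunctors

Let $M\in\mathcal M$, let $T$ be a tensor functor, and put $X=\mathbb Z[M]\otimes T$. We have
$$X(x)=\bigoplus_{K\subset h_x}X_K(x),\qquad X_K(x)=\bigoplus_{m\,:\,K_m=K}[m]\otimes T(x).$$
We write $\xi_K$ for the components of $\xi\in X(x)$. A subfunctor is *graded* if it contains the components of each of its elements.

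For $f:x\to y$ we have $K_{fm}=\{g: gf\in K_m\}$, which depends only on $f$ and $K_m$. So $X(f)$ maps each summand into a single summand. In particular, homogeneous elements generate graded subfunctors.

**Remark 2.4.** For vector spaces and $M=h_a$, knowing $K_m$ amounts to knowing the image of $m:a\to x$. The graded subfunctors are then the images, under Djament's integral $\omega$, of the subfunctors of a grassmannian functor.

**Proposition 2.5.** *The graded subfunctors of $X$ satisfy the ascending chain condition.*

*Proof.* The formula $Z(x,m)=X_{K_m}(x)$ defines a functor on $\mathcal A_M$. The ordered set of graded subfunctors of $X$ embeds in that of the subfunctors of $Z$. It suffices to show that $Z$ is noetherian.

If it is not, choose $S$ maximal such that $Z$ is not noetherian on $M\setminus S$. Take $M'\not\subset S$ as in Lemma 1.2, with $N=M$. For $(x,m)$ in $M'\setminus S$, each $m'\in M(x)$ with $K_{m'}=K_m$ equals $\alpha(m)$ for a unique $\alpha:M'\to M$. Sending $[\alpha(m)]\otimes t$ to $t$ in the summand indexed by $\alpha$ gives a natural embedding
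$$Z\hookrightarrow\bigoplus_{\alpha\in\operatorname{Hom}(M',M)}T\qquad\text{on }M'\setminus S .$$
The sum is finite, so $Z$ is noetherian on $M'\setminus S$ by Proposition 2.3. It is noetherian on $M\setminus(S\cup M')$ by maximality of $S$. This is a contradiction. ∎

## 3. Noetherianity of the functor $\mathbb Z[M]\otimes T$

### 3.1. Formal framework

Our induction bears on the following hypothesis, for $Q\in\mathcal M$.

$H_{noeth}(Q)$: *for every tensor functor $T$, the functor $\mathbb Z[Q]\otimes T$ is noetherian in $\mathcal F(\mathcal A;k)$.*

It passes from $Q$ to its subobjects.

**Lemma 3.1.** *Under $H_{noeth}(Q)$, the functor $\mathbb Z[Q]\otimes H_j(N;k)$ is noetherian for all $N\in\mathcal M$ and $j\ge0$. Here $H_j(N;k)$ sends $x$ to the homology of the abelian group $N(x)$.*

*Proof.* Let $\mathcal T$ be the class of functors having a finite filtration by subquotients of tensor functors. It is closed under subquotients and extensions. Since $\mathbb Z[Q]\otimes-$ is exact, it suffices to show that $H_j(N;Z)\in\mathcal T$ for every $Z\in\mathcal T$, with trivial action.

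The functor $N$ has a finite filtration with quotients killed by primes. The Hochschild–Serre spectral sequence, in which all actions are trivial, reduces us to the case $pN=0$. Long exact sequences reduce us further to the case where $Z$ is a subquotient of a tensor functor. Then $Z/pZ$ and the $p$-torsion $Z[p]$ are subquotients of tensor functors killed by $p$: in degree $0$ they are constant, and in positive degree they equal $Z$ or $0$.

The case $j=0$ is clear. For $j>0$, the universal coefficient theorem gives a natural exact sequence
$$0\to H_j(N;\mathbb Z)\otimes Z/pZ\to H_j(N;Z)\to H_{j-1}(N;\mathbb Z)\otimes Z[p]\to0,$$
with the last nonzero term omitted when $j=1$. By (A3), the outer terms lie in $\mathcal T$. ∎

For a subobject $L$ of an additive functor $h$, let $I_L$ be the kernel of $k[h]\to k[h/L]$. At each object it is the ideal of the group ring generated by the central elements $[l]-1$, $l\in L$, where $1=[0]$. Products of these ideals commute and are subfunctors of $k[h]$. Moreover $I_{L+L'}=I_L+I_{L'}$.

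**Proposition 3.2.** *Let $L_1,\dots,L_n$ be subobjects of $h\in\mathcal M$ such that $H_{noeth}(h/L_s)$ holds for each $s$. Then $k[h]/I_{L_1}\cdots I_{L_n}$ is noetherian.*

*Proof.* Put $\mathfrak a=I_{L_1}\cdots I_{L_{n-1}}$. By induction on $n$, it suffices to treat $\mathfrak a/\mathfrak aI_{L_n}$.

Let $Q=h/L_n$, and let $G=L_1\oplus\dots\oplus L_{n-1}$ act on $Q$ by translation, through the sum map. Let $B$ be the tensor product of the augmentation ideals of $\mathbb Z[L_1],\dots,\mathbb Z[L_{n-1}]$. Multiplication gives a natural epimorphism
$$k[Q]\otimes_{\mathbb Z[G]}B\twoheadrightarrow\mathfrak a/\mathfrak aI_{L_n}.$$

The tensor product of the two-term complexes $\mathbb Z[L_s]\to\mathbb Z$ gives a natural exact sequence of $G$-modules
$$0\to B\to C^0\to\dots\to C^{n-1}\to0,\qquad C^i=\bigoplus_{|J|=i}\mathbb Z[G/G_J].$$
Here $J\subset\{1,\dots,n-1\}$ and $G_J=\bigoplus_{s\in J}L_s$. Cut this sequence into short exact sequences and use the long exact sequences of Tor, starting from the right. We see that it suffices to prove the noetherianity of all the functors
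$$\operatorname{Tor}_j^{\mathbb Z[G]}\big(k[Q],\mathbb Z[G/G_J]\big)\simeq H_j(G_J;k[Q]).$$

Let $D\in\mathcal M$ be the kernel of $G_J\to Q$. At each object, $D$ is the stabilizer of every point of $Q$. Shapiro's lemma, applied to each orbit, shows that the natural map
$$\mathbb Z[Q]\otimes H_j(D;k)=H_j(D;k[Q])\to H_j(G_J;k[Q])$$
is surjective. Its source is noetherian by Lemma 3.1. ∎

### 3.2. Separation of the homogeneous components

We keep the notation $X=\mathbb Z[M]\otimes T$, with $T=E\otimes N_1\otimes\dots\otimes N_d$.

**Proposition 3.3.** *Suppose that $H_{noeth}(M/L)$ holds for every nonzero $L\subset M$. Let $F\subset X$ be a subfunctor and $\xi\in F(x)$. Let $F'$ be generated by $F$ and the components of $\xi$. Then $F'/F$ is noetherian.*

*Proof.* We may assume $\xi\ne0$. Let $K_0,\dots,K_r$ be the distinct subobjects of $h_x$ indexing the nonzero components $\xi_0,\dots,\xi_r$ of $\xi$. Number them so that $K_0$ is minimal among them. Let $F_1$ be generated by $F$ and $\xi_0$. It contains $\xi-\xi_0$, so by induction on $r$ it suffices to show that $F_1/F$ is noetherian. This is clear if $r=0$.

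Write each $\xi_s$ as a finite sum of tensors $[m]\otimes\varepsilon\otimes n_1\otimes\dots\otimes n_d$ with $K_m=K_s$. Let $h$ be the quotient of $h_x$ by the intersection of all the kernels $K_m$ and $K_{n_i}$ that occur. It embeds in a finite sum of copies of $M$ and the $N_i$, so $h\in\mathcal M$. We keep the notation $K_s$ for the image of $K_s$ in $h$. There are well-defined morphisms
$$\pi_s:k[h]\to X,\qquad[f]\mapsto X(f)(\xi_s).$$

The morphism $\pi_s$ kills $I_{K_s}^{d+1}$. Indeed, this ideal is spanned by the products $[f_0]\prod_{i=1}^{d+1}([f_i]-1)$ with $f_1,\dots,f_{d+1}\in K_s$. Such a product sends a term $[m]\otimes t$ of $\xi_s$ to
$$[f_0m]\otimes\sum_{J\subset\{1,\dots,d+1\}}(-1)^{d+1-|J|}\,T\Big(f_0+\sum_{i\in J}f_i\Big)(t),$$
which is zero by (A2).

Put $\mathfrak b=\prod_{s=1}^rI_{K_s}^{d+1}$. On $\mathfrak b$, the morphism $\pi_0$ agrees with $\pi_0+\dots+\pi_r$, whose image lies in $F$. So $F_1/F$ is a quotient of $k[h]/(I_{K_0}^{d+1}+\mathfrak b)$. Since $I_{K_0+K_s}^{2d+1}\subset I_{K_0}^{d+1}+I_{K_s}^{d+1}$, it is also a quotient of
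$$k[h]\Big/\prod_{s=1}^rI_{K_0+K_s}^{2d+1}.$$

Now $h/K_0$ embeds in $M$. By minimality of $K_0$, the image $L$ of $K_s$ in $M$ is nonzero for $s\ge1$. Thus $h/(K_0+K_s)$ embeds in $M/L$ and satisfies $H_{noeth}$. Proposition 3.2 concludes the proof. ∎

**Theorem 3.4.** *The hypothesis $H_{noeth}(M)$ holds for every $M\in\mathcal M$.*

*Proof.* The subobjects of $M$ satisfy the ascending chain condition. By noetherian induction, we may assume $H_{noeth}(M/L)$ for all $L\ne0$.

Let $F\subset X$ be a subfunctor. For a finite set $\Sigma$ of elements of $F$, let $F_\Sigma$ be the subfunctor generated by $\Sigma$, and $G_\Sigma$ the graded subfunctor generated by the components of its elements. By Proposition 2.5, we can choose $\Sigma$ with $G_\Sigma$ maximal. Then
$$F_\Sigma\subset F\subset G_\Sigma .$$
By Proposition 3.3, $G_\Sigma/F_\Sigma$ is a finite sum of noetherian subfunctors. So $F/F_\Sigma$ is finitely generated, and hence so is $F$. ∎

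### 3.3. The main results

*Proof of Theorem 3.* Clearly (1) implies (2). Since $k\ne0$, the map $S\mapsto k[S]$ is strictly increasing on set-subfunctors, so (2) implies (3).

Assume (3). By Proposition 1.3, the class $\mathcal M$ of all subquotients of the functors $M^n$ satisfies Hypothesis 1.4. Theorem 3.4, applied to $M^n$ and the constant tensor functor $k$, gives (1). ∎

*Proof of Theorem 2.* Conditions (2) and (3) are equivalent by Lemma 1.1. Condition (1) means that every $k[h_a]$ is noetherian. Since $h_a^2\simeq h_{a\oplus a}$, Theorem 3 shows that (1) and (2) are equivalent. ∎

**Remark 3.5.** For finitely generated projective modules over a finite ring, $h_a$ has only finitely many subobjects. So we recover the theorem of [PS, SS], without using Higman's lemma.

For the examples we use Maclagan's theorem [Ma]: the monomial ideals of a polynomial ring in finitely many variables contain no infinite antichain. Together with Dickson's lemma, it shows that every sequence of upward closed subsets of $\mathbb N^r$ has a descending subsequence.

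**Lemma 3.6.** *Suppose that every object of $\mathcal A$ is isomorphic to a finite direct sum of objects from a set $\mathcal I$. Let $M$ be additive. Suppose that the nonzero elements of the $M(x)$, $x\in\mathcal I$, are covered by finitely many families $(m_\nu)_{\nu\in\mathbb N^r}$, where $r$ may depend on the family, such that $\langle m_\mu\rangle\supset\langle m_\nu\rangle$ for $\mu\le\nu$. Then $M$ is narrow.*

*Proof.* To a subobject $L$ attach, for each family, the upward closed set $\{\nu:m_\nu\in L\}$. One subobject contains another exactly when the same is true of all these sets. It remains to extract a subsequence once for each family. ∎

*Proof of Corollary 4.* In each case we show that $h_a$ is narrow.

(1) Take for $\mathcal I$ the cyclic subgroups of $\mathbb Q/\mathbb Z$ of prime power order. A nonzero morphism from $a$ to one of them is given by a character $\chi:a\to\mathbb Q/\mathbb Z$ of order $p^e>1$, together with the order $p^{e+\nu}$ of the target. Each of the finitely many $\chi$ gives one family, indexed by $\nu\in\mathbb N$.

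(2) Take for $\mathcal I$ the shifts of the ring. Morphisms from $a$ to these are the homogeneous elements of the dual of $a$. Fix a homogeneous basis of this dual, of cardinality $s$. A nonzero homogeneous element is determined by its degree and its vector of coefficients $c\in R^s\setminus\{0\}$. For fixed $c$, these elements are the monomial multiples $t^\nu z_c$ of a single element $z_c$. This gives one family for each $c$.

(3) An unstable module $U$ defines an additive functor with $K(\mathbb F_2,d)\mapsto U^d$, and $h_a$ corresponds to a finite sum of free unstable modules $F(n_i)$. The module $F(n)$ embeds in $F(1)^{\otimes n}$. The module $F(1)$ has basis $u^{2^b}$, $b\ge0$, with total square $u^{2^b}+u^{2^{b+1}}$ [Sc, §1.6]. So it suffices to treat a finite sum $U=\bigoplus F(1)^{\otimes n_i}$, with $1\le n_i\le n$.

A basis monomial of $U$ has degree $d=\sum_j2^{b_j}$, with at most $n$ terms. Thus $d$ has at most $n$ nonzero binary digits, and the addition involves fewer than $n$ carries. Call a maximal block of zero digits below the leading digit of $d$ a *gap*.

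Consider a gap of length at least $n$, with lowest position $c$. If column $c$ of the addition received a term or a carry, then each of the columns $c,\dots,c+n-1$ would emit a carry, which is impossible. So no $b_j$ equals $c$, and the terms with $b_j<c$ add up to the residue $d'$ of $d$ modulo $2^c$. The only subsum equal to $d-d'$ is therefore the one formed by all $b_j>c$. By the Cartan formula, $Sq^{d-d'}$ increases exactly these $b_j$ by one.

The new degree $2d-d'$ is obtained from $d$ by lengthening the gap by one. By the same carry argument, its monomials have no $b_j$ in $\{c,c+1\}$. Hence $Sq^{d-d'}:U^d\to U^{2d-d'}$ is bijective. The description on monomials shows that lengthenings of different gaps commute.

Only finitely many nonzero homogeneous elements have a degree whose gaps all have length at most $n$. Each of them gives a family, by lengthening its gaps of length $n$. These families cover the nonzero homogeneous elements of $U$, and Lemma 3.6 applies. ∎

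We end with two examples which show that the hypotheses are sharp.

**Remark 3.7.** Let $\mathcal A$ be the category of vector bundles on the projective line over $\mathbb F_q$. Its morphism sets are finite. Its additive functors are the $\mathbb Z$-graded $\mathbb F_q[s,t]$-modules, which form a locally noetherian category. But pairwise non-proportional irreducible forms give morphisms $\mathcal O\to\mathcal O(n_i)$, none of which factors through another. So $\mathcal F(\mathcal A;k)$ is not locally noetherian for any $k\ne0$.

**Proposition 3.8.** *There is an additive functor $M$ such that $\mathbb Q[M]$ is noetherian and $\mathbb Q[M^2]$ is not.*

*Proof.* Let $\mathcal A$ be the category of finitely generated free right modules over the free algebra $R=\mathbb F_2\langle a,b\rangle$. Additive functors on $\mathcal A$ are identified with left $R$-modules. Choose a word $w_0w_1\cdots$ in $a,b$ which is not eventually periodic. Let $M$ have basis $(v_i)_{i\ge0}$, where $w_iv_i=v_{i+1}$ and the other letter kills $v_i$. Let $M_j$ be the span of the $v_i$ with $i\ge j$.

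The tails of the word are distinct, so any nonzero vector is sent to a basis vector by a suitable monomial. Also $M$ is free of rank one over $\mathbb F_2[a+b]$, since $a+b$ acts as the shift. Hence the nonzero submodules of $M$ are the $M_j$. An isomorphism $M_i\to M_j$ must send $v_i$ to $v_j$, which forces $i=j$. Consequently an element $m$ of the functor $M$ is determined by $K_m$.

The surjections $M_j\to M_j/M_{j+1}\simeq M/M_1$ violate (G). So $M\oplus M/M_1$ is not narrow, nor is $M^2$, and $\mathbb Q[M^2]$ is not noetherian.

Let $\xi=\sum c_m[m]$ have a nonzero element in its support, and choose $m$ in the support with $K_m$ minimal. Then $m\ne0$. The proof of Proposition 3.3, with $d=0$, shows that the subfunctor generated by $\xi$ contains a product of ideals $I_L$ of $\mathbb Q[\langle m\rangle]$, with $0\ne L\subset\langle m\rangle$. These ideals are idempotent, because $([l]-1)^2=-2([l]-1)$. So this subfunctor contains the ideal $I_{M_j}$ of $\mathbb Q[\langle m\rangle]$ for large $j$.

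Apply this first to elements $\xi$ supported on generators of $M_i$. Every proper quotient of $\mathbb Q[M_i]/\mathbb Q[M_{i+1}]$ is then a quotient of some $\mathbb Q[M_i/M_j]$. The latter is noetherian by Theorem 3, since $M_i/M_j$ is finite. So all the $\mathbb Q[M]/\mathbb Q[M_j]$ are noetherian. Applying it to general $\xi$, we see that every proper quotient of $\mathbb Q[M]/\mathbb Q[0]$ is a quotient of one of these. Hence $\mathbb Q[M]$ is noetherian. ∎

## Appendix. Finiteness properties and polynomial functors

**(A1) Noetherian functors.** A functor to modules is noetherian if and only if all its subfunctors are finitely generated. Noetherian functors are closed under subquotients and extensions. A functor whose proper quotients are all noetherian is noetherian.

Restriction to a full subcategory preserves noetherianity, since a subfunctor of the restriction is the restriction of the subfunctor it generates. Conversely, if finitely many full subcategories together contain all the objects, a functor that is noetherian on each of them is noetherian.

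**(A2) Polynomial functors.** Let $G$ be a subquotient of the tensor product of a constant functor and $d$ additive functors. Expanding the tensor product shows that
$$\sum_{J\subset\{1,\dots,r\}}(-1)^{|J|}\,G\Big(u_0+\sum_{i\in J}u_i\Big)=0$$
for all parallel morphisms $u_0,\dots,u_r$ with $r>d$.

The functor $\Theta$ of §2.2 is noetherian. To see this, let $G\subset\Theta$ be a subfunctor. Apply the identity above repeatedly to the coordinate projections of $\Lambda^n$. It writes the identity of $G(\Lambda^n)$ as an integral combination of maps factoring through $G(\Lambda^d)$. Moreover, each element of $\Theta(U)$ comes from a finite submodule of $U$. As $\Lambda$ is semisimple, this submodule is a retract both of $U$ and of some $\Lambda^n$. So $G$ is generated by $G(\Lambda^d)$, which is a submodule of the finitely generated $k$-module $\Theta(\Lambda^d)$.

**(A3) Homology of elementary abelian groups.** For an $\mathbb F_p$-vector space $V$ and $j>0$, the group $H_j(V;\mathbb Z)$ embeds naturally in a finite direct sum of tensor powers $V^{\otimes r}$, $1\le r\le j$.

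Suppose first that $V$ is finite. By the Künneth formula, $H_j(V;\mathbb Z)$ is killed by $p$, so it embeds in $H_j(V;\mathbb F_p)$. The algebra $H^*(V;\mathbb F_p)$ is generated by $H^1=V^*$ and its image under the Bockstein. Hence $H^j(V;\mathbb F_p)$ is a natural quotient of a finite sum of tensor powers of $V^*$, and we dualize. The general case follows by filtered colimits. See [Br] for the homology of groups used here and in §3.1.
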